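\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}\newcommand{\bbC}{\mathbb C}\newcommand{\bbF}{\mathbb F}
\newcommand{\bbL}{\mathbb L}\newcommand{\bbN}{\mathbb N}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calA}{\mathcal A}\newcommand{\calB}{\mathcal B}\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}\newcommand{\calO}{\mathcal O}\newcommand{\calP}{\mathcal P}
\newcommand{\fF}{\mathfrak F}\newcommand{\fL}{\mathfrak L}\newcommand{\fM}{\mathfrak M}
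\newcommand{\fN}{\mathfrak N}\newcommand{\fS}{\mathfrak S}\newcommand{\fT}{\mathfrak T}
\newcommand{\fY}{\mathfrak Y}\newcommand{\fm}{\mathfrak m}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bT}{\mathbf T}\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Th}{th}\DeclareMathOperator{\rk}{rk}
\newcommand{\BM}{\mathrm{BM}}\newcommand{\op}{\mathrm{op}}\newcommand{\off}{\mathrm{off}}

\begin{document}
\title[Preprojective and critical Hall algebras over the integers]
{Preprojective and critical Hall algebras in integral $K$-theory and cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
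\subjclass[2020]{Primary 14N35; Secondary 17B37, 14F43, 19L47}
\keywords{Hall algebra, quiver with potential, equivariant $K$-theory, algebraic cobordism, quiver variety.}

\begin{abstract}
Yang and Zhao identified the preprojective cohomological Hall algebra (CoHA) of a quiver, in rational Borel--Moore homology, with the critical CoHA of Ginzburg's quiver with potential. We prove that the algebraic preprojective Hall algebra is isomorphic to an explicit twist of the topological critical one, over the integers. This holds in equivariant $K$-theory, with no completion or localization, and in the theories obtained from cobordism, with no condition on the formal group law. It holds for every quiver, and also for the non-symmetric quivers with potential which arise as abelian covers of Ginzburg's. As an application, the integral $K$-theoretic Hall algebra of any quiver is free over the representation ring of the torus. Under a mild condition on the torus, it embeds in the shuffle algebra and acts faithfully on quiver varieties.
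\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the comparison of two cohomological Hall algebras (CoHA) attached to a finite quiver $Q$. One of them is defined by algebraic geometry, and the other by topology.

The preprojective CoHA $\calP(A)$ of Schiffmann--Vasserot \cite{SV1} and Yang--Zhao \cite{YZ1} is the homology of the stack of representations of the preprojective algebra of $Q$. The homology is taken in an oriented theory $A$, such as Chow groups, $K$-theory of coherent sheaves, or algebraic cobordism. This algebra acts on the $A$-homology of Nakajima quiver varieties. The critical CoHA of Kontsevich--Soibelman \cite{KS} is built from the vanishing cycles of a potential $W$ on Ginzburg's quiver $\widehat Q$.

The main theorem of Yang--Zhao \cite{YZ2} states that, in rational Borel--Moore homology, the two algebras and their actions on quiver varieties agree up to a sign; see also \cite{RS} and Davison's appendix there. The comparison has since been extended to $2$-Calabi--Yau categories \cite[Theorem 2.18]{DHKSV}, building on \cite{Kin}. These results have rational coefficients and a topological theory on both sides. A formal version for odd formal group laws is noted in \cite{YZ2}; it excludes $K$-theory and cobordism. There is also a $K$-theoretic version which is algebraic on both sides, with graded matrix factorizations in place of vanishing cycles \cite{P,VV}.

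In the present paper we compare the algebraic side with the topological side, integrally. We consider pairs $(A,E)$ of the following two kinds.
\begin{enumerate}
\item[(a)] $E$ is any complex oriented commutative ring spectrum, and $A=\Omega\otimes_{\bbL}E^*$ is obtained from algebraic cobordism. Both are made equivariant by the Borel construction.
\item[(b)] $A$ is the Grothendieck group of equivariant coherent sheaves, and $E$ is equivariant topological $K$-theory. Neither is completed.
\end{enumerate}
We also enlarge the class of quivers with potential. We allow $\widehat Q$ to be twisted by a freely acting automorphism $\tau$ of $Q$, so that the loop at a vertex $i$ becomes an arrow $i\to\tau i$ (\S\ref{sec:quiver}). This class contains the McKay quivers of all finite abelian subgroups of $\mathrm{SL}_3$. Finally, $D$ is a torus rescaling the arrows and preserving $W$; it may be trivial.

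\begin{thm}[Theorem \ref{thm:main}]\label{thmA}
For all $Q,\tau,D$, and all $(A,E)$ as in (a) or (b), the following holds.
\begin{enumerate}
\item There is a natural isomorphism of graded algebras $\Xi:\calP(A)\to\calH^\epsilon(E)$. The target is the critical CoHA of $(\widehat Q,W)$, with its product twisted by the unit $\epsilon$ of \eqref{eq:eps}.
\item Each graded piece is a free $R(D)$-module in case (b), and a topologically free $E_D(\mathrm{pt})$-module in case (a).
\item For every framing $w$, the algebra $\calH^\epsilon(E)$ acts on $\bigoplus_vE_{G_w\times D}(\fM(v,w))$. The cycle class map satisfies $\cl(m\cdot a)=\cl(m)\cdot\Xi(a)$ for $a\in\calP(A)$ and $m\in A_{G_w\times D}(\fM(v,w))$.
\item Suppose that $D$ satisfies Assumption \ref{ass} and, in case (a), that $E^*$ is a torsion-free group. Then $\calP(A)$ embeds in the shuffle algebra. The actions in (3), summed over $w$, are faithful.
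\end{enumerate}
\end{thm}

For $\tau=1$ and ordinary cohomology, $\epsilon$ is a sign which is absorbed by $(-1)^{\binom v2}$. Taking $E=H\bbQ$ then gives the theorem of \cite{YZ2}. Examples in \S\ref{sec:sharp} show that the twist and the freeness of $\tau$ are needed, and that the shuffle embedding fails modulo $2$.

In rational homology and for $\tau=1$, freeness and the shuffle embedding are due to Davison \cite{D2} and Schiffmann--Vasserot \cite{SV2}. In $K$-theory, torsion-freeness was studied by Varagnolo--Vasserot \cite{VV}, and Negu\c t \cite{Ne} determined the algebra over the fraction field of $R(D)$. In case (b) above, neither integers nor elements of $R(D)$ are inverted. For the smooth quiver varieties, the corresponding comparison of algebraic and topological $K$-theory is due to Nakajima \cite[\S7]{Na}.

Uncompleted $K$-theory sees the fixed loci of all elements of finite order. These fixed loci are representation varieties for twisted quivers, so the twisted case is needed even to prove Theorem \ref{thmA} for $\tau=1$. The main geometric input is the following.

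\begin{thm}[Theorem \ref{thm:S}]\label{thmB}
For all $Q,\tau$ and $v$, the integral Borel--Moore homology of the twisted preprojective stack $[\Lambda_v/G_v]$ is torsion-free and vanishes in odd degrees. The cycle class map identifies it with the Chow group.
\end{thm}

For $\tau=1$, the rational homology is pure by \cite{D2}. That proof uses the integrality theorem for symmetric quivers, whereas for $\tau\ne1$ the quiver $\widehat Q$ is in general not symmetric. The classes of the twisted stacks in the Grothendieck ring were studied by Mozgovoy \cite{Mo}.

As in \cite{D2}, we reduce dimension along the opposite arrows and stratify by Jordan type. Collision of eigenvalues makes the Chow group of the untwisted loop-nilpotent locus a commutative ring, and its twisted analogue a module over this ring. We prove that the ring is polynomial and the module is free. A basis for the whole stack is then obtained by letting the eigenvalues move.

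Several ideas here have earlier forms. Jindal--Negu\c t \cite{JN} described the loop-nilpotent CoHA over $\bbZ$ and proved that it is supercommutative at $\hbar=0$. Factorization over the eigenvalues is used in \cite{DHKSV}. Our leading term computation is modelled on the filtration of Coulomb branches in \cite{BFN}. Our coproduct is a variant of the localized coproduct of \cite{D1}. We use it as in the theorems of Borel and Milnor--Moore \cite{MM}; compare \cite{DM} for quivers without potential.

\section{The critical CoHA in an oriented theory}

\subsection{Twisted quivers with potential}\label{sec:quiver}
Let $Q=(I,H)$ be a finite quiver, possibly with edge loops. Let $\tau$ be an automorphism of $Q$ of order $n\ge1$, such that the group $\langle\tau\rangle$ acts freely on $I$. The quiver $\widehat Q$ has vertex set $I$ and arrow set $H\sqcup H^{\op}\sqcup C$. Here $H^{\op}$ has an arrow $h^*:\tau j\to i$ for each $h:i\to j$ in $H$, and $C$ has an arrow $l_i:i\to\tau i$ for each $i\in I$. The potential is
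\[
W=\sum_{h:i\to j}h^*\big(l_j\,h-\tau(h)\,l_i\big).
\]
Let $D$ be a torus, with characters $\hbar$ and $t_h=t_{\tau h}$, written additively. It scales $h,h^*,l_i$ with weights $t_h$, $\hbar-t_h$, $-\hbar$ respectively.

For $v\in\bbN^I$, let $V$ be an $I$-graded complex vector space of dimension $v$. Put $G_v=\prod_i\GL(V^i)$ and $\bG_v=G_v\times D$, and let $T_v\subset G_v$ be a maximal torus. We write points of the representation space as
\[
(x,x^*,l)\in\bM_v=\bM_{H,v}\oplus\bM_{H^{\op},v}\oplus\bM_{C,v}.
\]
Put $\bX_v=\bM_{H,v}\oplus\bM_{H^{\op},v}$ and $\bY_v=\bM_{H,v}\oplus\bM_{C,v}$. The function $\tr W$ is linear in $l$, so $\tr W=\langle\mu(x,x^*),l\rangle$ for a map $\mu:\bX_v\to\bM_{C,v}^*$. It is also linear in $x^*$. The two resulting zero loci are
\[
\Lambda_v=\mu^{-1}(0)\subset\bX_v,\qquad
\bL_v=\{(x,l)\mid l_jx_h=x_{\tau h}l_i\text{ for all }h:i\to j\}\subset\bY_v .
\]
For $\tau=1$, the map $\mu$ is the moment map.

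\begin{lemma}\label{lem:fixed}
Let $\Gamma\subset T_v\times D$ be a finite subgroup. Then $\Lambda_v^\Gamma\subset\bX_v^\Gamma$ is the pair $\Lambda_{v'}\subset\bX_{v'}$ attached to some $(Q',\tau')$ as above, with $T_{v'}=T_v$ and the same torus $D$.
\end{lemma}
\begin{proof}
The space $V$ is graded by $I\times\widehat\Gamma$; let $v'$ be its dimension vector. Let $Q'$ have an arrow $(i,\gamma)\to(j,\gamma-t_h)$ for each $h:i\to j$ and $\gamma\in\widehat\Gamma$. Put $\tau'(i,\gamma)=(\tau i,\gamma+\hbar)$. Then $\langle\tau'\rangle$ acts freely, $\bM_v^\Gamma=\bM_{v'}$, and the trace functions agree. Finally, $\mu$ maps $\bX_v^\Gamma$ to $(\bM_{C,v}^*)^\Gamma$.
\end{proof}

\subsection{Cohomology theories}
Let $(A,E)$ be as in (a) or (b). In case (a), equivariant groups are degreewise inverse limits over the finite-dimensional approximations to the Borel construction. For $E=H\bbZ$ we have $A=\CH$ by \cite{LM}. In case (b), $E=K^0\oplus K^1$ is representable $K$-theory, equivariant for a maximal compact subgroup.

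For a closed invariant subset $Z$ of a smooth $\bG$-variety $X$, we write $E_{\bG,Z}(X)=E^*_{\bG}(X,X\setminus Z)$. If $Z$ is a subvariety, this is its Borel--Moore homology, and there is a cycle class map
\[
\cl:A_{\bG}(Z)\to E_{\bG,Z}(X).
\]
It commutes with exterior products, proper pushforwards and refined Gysin pullbacks; see \cite{LM}, \cite[Chapter 19]{F} and \cite[\S5.5]{CG}.

Let $\Th(N)$ denote the Thom class of a representation $N$. A Hermitian metric, invariant under a maximal compact subgroup, gives a conjugate-linear isomorphism $\sigma:N\to N^*$ with $\langle\sigma y,y\rangle=|y|^2$. We define the unit $\epsilon(N)$ by
\begin{equation}\label{eq:eps}
\sigma^*\Th(N^*)=\epsilon(N)\Th(N).
\end{equation}
In case (a), it is the product of $[-1]_F(z)/z$ over the Chern roots $z$ of $N$, where $F$ is the formal group law. In case (b), it is $(-1)^{\rk N}\det N$.

\subsection{The critical multiplication}
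We use the rapid decay form of critical cohomology \cite[\S4]{KS}, and set
\[
\calH(E)_v=E^*_{\bG_v}\big(\bM_v,\{\re\tr W>0\}\big).
\]
Since $\tr W$ is homogeneous, for $E=H\bbQ$ this is the cohomology of the sheaf of vanishing cycles. By Verdier duality it is the space used in \cite{YZ2}.

Let $v=v_1+v_2$, and let $V_1\subset V$ have dimension $v_1$. Let $P\subset G_v$ be its stabilizer, with Levi subgroup $L$. A subscript $v_1,v_2$ denotes the subspace of maps preserving $V_1$. We have the projection $p:\bM_{v_1,v_2}\to\bM_{v_1}\times\bM_{v_2}$ and the proper map $\psi:G_v\times_P\bM_{v_1,v_2}\to\bM_v$. The exterior product of $a\in\calH(E)_{v_1}$ and $b\in\calH(E)_{v_2}$ is supported where $\re(\tr W\boxplus\tr W)\le0$. The critical product is $\psi_*p^*(a\times b)$.

We denote by $\calH^\epsilon(E)$ the same graded group with the product
\begin{equation}\label{eq:crit}
a\cdot b=\psi_*\big(\epsilon(N)\,p^*(a\times b)\big),\qquad N=\bM_{C,v}/\bM_{C,v_1,v_2}.
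\end{equation}
It is associative by the usual argument \cite{KS}, because $\epsilon$ is multiplicative.

The set $\{\re\tr W>0\}$ is a bundle of half-spaces over $\bX_v\setminus\Lambda_v$, and also over $\bY_v\setminus\bL_v$. Pullback along $\pi:\bM_v\to\bX_v$ and along $\bM_v\to\bY_v$ therefore gives the dimension reduction isomorphisms
\begin{equation}\label{eq:dr}
E_{\bG_v,\Lambda_v}(\bX_v)\xrightarrow[\ \cong\ ]{\pi^*}\calH(E)_v\xleftarrow[\ \cong\ ]{}E_{\bG_v,\bL_v}(\bY_v).
\end{equation}

\section{The preprojective CoHA and its comparison map}

\subsection{The preprojective multiplication}
Let $\calP(A)=\bigoplus_vA_{\bG_v}(\Lambda_v)$. We keep the letters $p,\psi$ for the analogous maps with $\bX$ in place of $\bM$. Put $Z=p^{-1}(\Lambda_{v_1}\times\Lambda_{v_2})\subset\bX_{v_1,v_2}$.

On $\bM_{v_1,v_2}$, the function $\tr W$ depends only on the diagonal blocks. Hence $\mu$ maps $Z$ to $N^*=\bM_{C,v_1,v_2}^\perp$. Let $\mu^\sharp$ be the refined Gysin pullback to the zero locus of this section. The product is
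\begin{equation}\label{eq:prep}
a\cdot b=\psi_*\,\mu^\sharp\,p^*(a\times b).
\end{equation}
Let $\mu_N$ be the component of $\mu$ in $N^*$ for the block decomposition. For $\tau=1$, formula \eqref{eq:prep} is the product of \cite{YZ1,YZ2}: the map pulled back along there is, $L$-equivariantly, $(p,\mu_N):\bX_{v_1,v_2}\to\bX_{v_1}\times\bX_{v_2}\times N^*$.

The same formula defines a product on $\calP(E)=\bigoplus_vE_{\bG_v,\Lambda_v}(\bX_v)$, where $\mu^\sharp$ is the cup product with $\mu_N^*\Th(N^*)$. The map $\cl:\calP(A)\to\calP(E)$ is multiplicative.

\subsection{Modules from quiver varieties}
For $w\in\bbN^I$, add maps $\mathbf i_k:\bbC^{w^k}\to V^k$ and $\mathbf j_k:V^{\tau k}\to\bbC^{w^k}$, of $D$-weights $0$ and $\hbar$. Add $\sum_k\mathbf j_kl_k\mathbf i_k$ to the potential. Let $\bX_{v,w}^{ss}$ be the set of $(x,x^*,\mathbf i,\mathbf j)$ such that $\ker\mathbf j$ contains no nonzero graded subspace stable under $x$ and $x^*$. Let $\Lambda^{ss}_{v,w}\subset\bX^{ss}_{v,w}$ be the zero locus of $\mu+\mathbf i\mathbf j$. The group $G_v$ acts freely, and $\fM(v,w)=\Lambda^{ss}_{v,w}/G_v$ is the quiver variety. We write $E_{G_w\times D}(\fM(v,w))$ for its Borel--Moore homology.

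Replace $\bX_{v_1,v_2}$ by the set of points of $\bX^{ss}_{v,w}$ which preserve $V_1$ and satisfy $\operatorname{im}\mathbf i\subset V_1$. This set maps smoothly to $\bX^{ss}_{v_1,w}\times\bX_{v_2}$. Then \eqref{eq:prep} defines the right action of the preprojective CoHA on the homology of quiver varieties, as in \cite{YZ1}. Likewise, \eqref{eq:crit} defines an action of $\calH^\epsilon(E)$ on the critical cohomology of the spaces $\bX^{ss}_{v,w}\times\bM_{C,v}$. The map $\pi^*$ identifies the latter with $E_{G_w\times D}(\fM(v,w))$.

\subsection{Comparison of the multiplications}
\begin{prop}\label{prop:mult}
The map $\pi^*:\calP(E)\to\calH^\epsilon(E)$ is an isomorphism of algebras. It identifies the two actions on $\bigoplus_vE_{G_w\times D}(\fM(v,w))$.
\end{prop}
\begin{proof}
Let $c=p^*(a\times b)$, a class on $\bX_{v_1,v_2}$ with support in $Z$. The map $\psi$ in \eqref{eq:crit} factors as
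\[
G_v\times_P\bM_{v_1,v_2}\hookrightarrow(G_v\times_P\bX_{v_1,v_2})\times\bM_{C,v}\to\bX_v\times\bM_{C,v}.
\]
Pushforward along the second map commutes with $\pi^*$ by base change. Let $l_N$ be the image of $l$ in $N$. It suffices to prove the equality
\begin{equation}\label{eq:thom}
c\cup\mu_N^*\Th(N^*)=\epsilon(N)\,c\cup l_N^*\Th(N)
\end{equation}
on $\bX_{v_1,v_2}\times\bM_{C,v}$, with supports in $\{\re\tr W\le0\}$. We may work equivariantly for a maximal compact subgroup of $L\times D$. By \eqref{eq:eps}, the right side is $c\cup(\sigma l_N)^*\Th(N^*)$.

Consider the homotopy $f_s=(1-s)\mu_N+s\,\sigma l_N$, for $0\le s\le1$. On $Z\times\bM_{C,v}$ we have $\tr W=\langle\mu_N,l_N\rangle$, and hence
\[
\re\langle f_s,l_N\rangle=(1-s)\re\tr W+s|l_N|^2 .
\]
This is positive wherever $\re\tr W>0$. So the product $c\cup f_s^*\Th(N^*)$ is supported in $\{\re\tr W\le0\}$ throughout the homotopy, which proves \eqref{eq:thom}. The argument is unchanged when the first factor is framed.
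\end{proof}

We define $\Xi=\pi^*\circ\cl$. It remains to show that $\cl$ is bijective, which occupies the next three sections.

\section{The loop-nilpotent locus}\label{sec:nil}

The torus $D$ plays no role in this section or the next. Chow groups and Borel--Moore homology of quotient stacks are those of \cite{EG}. They have integer coefficients and are indexed by dimension.

\subsection{Cellular stacks and specialization}
Following \cite{DLP}, we say that a quotient stack has \emph{property (S)} if its odd Borel--Moore homology vanishes, and each cycle class map $\CH_d\to H^{\BM}_{2d}$ is an isomorphism of free groups of finite rank.

A \emph{cell} is a stack $[U/G]$, where $U$ is a representation of $G$, and $G$ is an extension of a product of general linear groups by a unipotent group. A stack is \emph{cellular} if it has a finite filtration by closed substacks whose reduced differences are cells.

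\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item If a closed substack and its complement have property (S), then so does the whole stack. The localization sequence of Chow groups is then split short exact.
\item Cellular stacks have property (S), and products of cellular stacks satisfy the K\"unneth formula for Chow groups. Their Chow groups are unchanged by a field extension $\bbC\subset K$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the long exact sequence in homology breaks into short exact sequences, and a diagram chase gives the claim. For a cell, all the groups in (2) are rings of partially symmetric polynomials. Property (S) and the K\"unneth formula follow from (1) by induction. Extension of the field is surjective by the same induction, and injective by specialization to a $\bbC$-point.
\end{proof}

Let $\fY$ be a quotient stack over an affine space $S$, defined over a field $K\supset\bbC$. For $\xi\in\CH(\fY)$ and $s\in S(K)$, write $\xi_s\in\CH(\fY_s)$ for the Gysin pullback.

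\begin{lemma}\label{lem:sp}
The class $\xi_s$ depends only on the restriction of $\xi$ over a dense open subset of $S$.
\end{lemma}
\begin{proof}
Suppose $\xi$ is supported over a hypersurface. Choose a line through $s$ which is not contained in it. The pullback of $\xi$ to this line is supported over finitely many points. Its pullback to $s$ vanishes, because the normal bundle of $s$ in the line is trivial.
\end{proof}

\subsection{Collision of eigenvalues}
Consider the stacks
\[
\fL_v=[\bL_v/G_v]\ \subset\ \calE_v=[\bY_v/G_v]\ \longrightarrow\ \fT_v=[\bM_{C,v}/G_v].
\]
The stack $\fT_v$ is smooth, and $\calE_v$ is a vector bundle over it. The operator $u=l^n$ preserves each $V^i$, and on $\bL_v$ it commutes with $x$.

Let $B_v$ be the affine space of $I$-tuples of monic polynomials of degrees $v^i$. The characteristic polynomials of $u$ define $\chi:\fL_v\to B_v$. For $S\to B_v$, let $\fL_S$ be the base change. Let $\fN_v=[\bN_v/G_v]$ be the fiber on which $u$ is nilpotent. It is cellular: there are finitely many classes of nilpotent $l$, and the equations are linear in $x$.

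Let $Q^0=Q/\langle\tau\rangle$, equipped with the identity automorphism. We mark the corresponding objects with a superscript $0$, and we regard dimension vectors of $Q^0$ as $\tau$-invariant elements of $\bbN^I$. Fix a set $I^0\subset I$ of representatives of the orbits. We use three facts.
\begin{enumerate}
\item[(F1)] If the eigenvalues of $u$ fall into two disjoint groups, then $(V,x,l)$ is canonically a direct sum. This also holds in families.
\item[(F2)] Where $u$ is invertible, $v$ is $\tau$-invariant, and $(V,l)\mapsto(V^i,u)_{i\in I^0}$ identifies $\fT_v$ with $\fT^0_v$. Each orbit of arrows contains a unique $h:i\to\tau^kj$ with $i,j\in I^0$ and $0\le k<n$. The formulas $x_{\tau^rh}=l^{r+k}x^0_hl^{-r}$, for $0\le r<n$, embed $\calE^0_v$ as a subbundle of $\calE_v$ over this locus. They identify $\fL_v^0$ with $\fL_v$ there.
\item[(F3)] For $Q^0$, adding a scalar to $u$ is an automorphism of $\calE^0_v$ preserving $\fL^0_v$.
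\end{enumerate}
Let $b=u^{v_0}\prod_c(u-c)^{v_c}\in B_v(K)$, where $c$ runs over distinct nonzero elements of $K$. The fiber $\fL_b$ is empty unless all these $v_c$ are $\tau$-invariant, and in that case
\begin{equation}\label{eq:fiber}
\fL_b\cong\Big(\prod_{c\neq0}\fN^0_{v_c}\times\fN_{v_0}\Big)_K .
\end{equation}

Put
\[
\calA=\bigoplus_v\CH(\fN^0_v),\qquad\calB=\bigoplus_v\CH(\fN_v).
\]
These groups are bigraded by $v$ and by the dimension $d$. Each bigraded piece is free of finite rank, and for fixed $v$ the dimension $d$ is bounded above. We write $1$ for the generator in degree $v=0$.

Let $a_r\in\calA_{v_r}$ for $1\le r\le k$, and let $m\in\calB_{v_0}$. Map $S=\bbA^k$ to $B_v$ by $t\mapsto u^{v_0}\prod_r(u-t_r)^{v_r}$. Over the open set $U$ of distinct nonzero coordinates, we have $\fL_U=U\times\prod_r\fN^0_{v_r}\times\fN_{v_0}$. Choose any extension $\xi\in\CH(\fL_S)$ of $[U]\times a_1\times\dots\times a_k\times m$, and define
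\[
a_1\cdots a_k\cdot m=\xi_0\in\calB .
\]
This is well defined by Lemma \ref{lem:sp}, and it is symmetric in the $a_r$. Applying the construction to $Q^0$ with $m=1$ defines $a_1\cdots a_k\in\calA$.

\begin{lemma}\label{lem:fusion}
For any field $K\supset\bbC$ and any $t\in K^k$, we have, under \eqref{eq:fiber},
\[
\xi_t=\mathop{\times}_{c\ne0}\Big(\prod_{t_r=c}a_r\Big)\times\Big(\prod_{t_r=0}a_r\cdot m\Big).
\]
These operations make $\calA$ a commutative bigraded ring, and $\calB$ a bigraded $\calA$-module.
\end{lemma}
\begin{proof}
Group the coordinates of $t$ by their values. By (F1) and (F2), near $t$ the family $\fL_S$ is the product of the families attached to these groups. The exterior product of extensions for the groups agrees generically with $\xi$. Lemma \ref{lem:sp} and (F3) give the formula.

Now pull $\xi$ back to the line $t_1=\dots=t_j$, $t_{j+1}=\dots=t_k=0$. Apply the formula at the generic point of this line, and then specialize to $0$. We obtain
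\[
a_1\cdots a_k\cdot m=(a_1\cdots a_j)\cdot(a_{j+1}\cdots a_k\cdot m).
\]
For $Q^0$ we also have $a\cdot1=a$, by (F3). The ring and module axioms follow.
\end{proof}

\subsection{Leading terms}
\begin{lemma}\label{lem:lead}
Let $p$ be a prime, and let $a\in\calA_v$ be not divisible by $p$. Then
\begin{enumerate}
\item[(i)] $a^2\in\calA$ is not divisible by $p$;
\item[(ii)] $a\cdot1\in\calB$ is not divisible by $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\in I^0$, list in decreasing order the degrees of the invariant factors of $l$ on $\bigoplus_{k=0}^{n-1}V^{\tau^ki}$. We call the resulting multipartition the \emph{type} of $(V,l)$. Order multipartitions lexicographically; this order is compatible with termwise addition. The sum of the first $r$ parts is the largest dimension of a submodule generated by $r$ vectors, so it can only drop under specialization. Hence the conditions ``type $\le\nu$'' and ``type $<\nu$'' are closed.

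The cells $\fN^0_\lambda$ of $\fN^0_v$ are indexed by Jordan types. After changing $a$ by a multiple of $p$, we may assume that it comes from $\fN^0_{\le\lambda}$, and that its restriction to $\fN^0_\lambda$ is not divisible by $p$. Let $T_\lambda$ be the torus scaling the Jordan blocks. The pullback $a_\lambda$ of this restriction to the polynomial ring $\CH^*(BT_\lambda)$ is again not divisible by $p$.

Both classes in the lemma are specializations in a family $\fL_S$ over $S=\bbA^1$. In (i) we work with $Q^0$, and put $f_t=l(l-t)$. In (ii) we put $f_t=l^n-t$. Let $e=\deg f_t$, and
\[
M_t=\bigoplus_{i\in I^0}\bigoplus_r\bbC[l]/\big(f_t^{\lambda^i_r}\big),
\]
where the generators of the $i$-th summand are placed at the vertex $i$. The torus $T_\lambda$ acts on $M_t$ by scaling the cyclic summands.

Define $\fY\subset\fL_S$ as follows. Over $t\neq0$, it is $\fN^0_{\le\lambda}\times\fN^0_{\le\lambda}$ in (i), and $\fN^0_{\le\lambda}$ in (ii). Over $0$, it is the locus of type $\le e\lambda$. Then $\fY$ is closed, and we may choose the extension $\xi$ on $\fY$.

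Let $\fY^\circ\subset\fY$ be the reduced locus where $(V,l)\cong M_t$. We claim that it is open. For $t\ne0$, it is the locus of type exactly $e\lambda$. For $t=0$, it is open and closed in that locus, since the ranks of the powers of $l$ on the spaces $V^j$ are locally constant there. The claim follows.

Next we show that $\fY^\circ$ is smooth over $S$. We have
\[
\Hom\big(\bbC[l]/(f_t^j),\bbC[l]/(f_t^k)\big)\cong\bbC[l]/\big(f_t^{\min(j,k)}\big),
\]
and the dimensions of the $\bbZ/n$-graded pieces of this space do not depend on $t$. Let $\calO$ be the reduced variety of pairs $(l,t)$ with $(V,l)\cong M_t$, and let $G$ be the gauge group. The spaces $\Hom(M_t,(V,l))$ form a vector bundle on $\calO$. Its open subset of isomorphisms is $G\times S$. So $G\times S\to\calO$ is smooth and surjective, and therefore $\calO$ is smooth over $S$. By the same dimension count, $\fY^\circ$ is a vector bundle over $[\calO/G]$.

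The family $M_t$, with $x=0$, gives a morphism of smooth stacks $S\times BT_\lambda\to\fY^\circ$ over $S$. The pullback of $\xi$ lies in $\CH^*(S\times BT_\lambda)=\CH^*(BT_\lambda)$. Evaluating at $t=1$, we see that it is $a_\lambda^2$ in (i) and $a_\lambda$ in (ii). Evaluating at $t=0$, we conclude that $\xi_0\in\CH(\fY_0)$ is not divisible by $p$. By Lemma \ref{lem:cell}, this group is a direct summand of $\calA$ in (i), and of $\calB$ in (ii).
\end{proof}

\subsection{A coproduct}
Let $v=v'+v''$, and let $S\to B_v$ be a morphism. The direct sum map $\rho:\calE_{v'}\times\calE_{v''}\to\calE_v$ is a regular embedding followed by a smooth map. It gives a refined pullback
\[
\rho^!:\CH(\fL_S)\to\CH(\fF_S),\qquad\fF_S=(\fL_{v'}\times\fL_{v''})\times_{B_v}S .
\]
Tensoring the second summand $V''$ with a line defines $\fF_S\times B\Gm\to\fF_S$. Let $\theta:\CH(\fF_S)\to\CH(\fF_S)[z]$ be the pullback.

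Let $\calE^{\off}$ be the bundle of off-diagonal blocks of $x$. The group $\Gm$ acts on it with weights $\pm1$. So the pullback $\theta(e(\calE^{\off}))$ of its Euler class is a polynomial in $z$ with leading coefficient $\pm1$. We can therefore define
\[
\Delta_{v',v''}=\theta\big(e(\calE^{\off})\big)^{-1}\,\theta\rho^!:\ \CH(\fL_S)\to\CH(\fF_S)(\!(z^{-1})\!).
\]
This operation commutes with open restriction and with Gysin pullback in $S$. Take for $S$ the point $u^v$, and sum over $v'+v''=v$. By the K\"unneth formula, we get maps
\[
\Delta:\calB\to(\calB\otimes\calB)(\!(z^{-1})\!),\qquad\Delta:\calA\to(\calA\otimes\calA)(\!(z^{-1})\!).
\]

\begin{lemma}\label{lem:cop}
We have $\Delta(a\cdot m)=\Delta(a)\cdot\Delta(m)$ for $a\in\calA$ and $m\in\calB$. Moreover, for $m\in\calB_v$ we have $\Delta_{v,0}(m)=m\otimes1$, and the coefficient of $z^0$ in $\Delta_{0,v}(m)$ is $1\otimes m$.
\end{lemma}
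\begin{proof}
The last two claims are immediate from the definition. Let $a\in\calA_{v_1}$ and $m\in\calB_{v_2}$. Let $\xi$ be an extension of $[U]\times a\times m$ over $S=\bbA^1$, where $U=S\setminus\{0\}$. We first compute $\Delta_{v',v''}(\xi)$ over $U$.

Let $\fT'\subset\fT^0_{v_1}\times\fT_{v_2}$ be the open substack where $u$ is invertible on the first factor and the two spectra are disjoint. By (F2), direct sum defines a map $\fT'\to\fT_v$. This map is \'etale, because there are no homomorphisms or extensions between the two summands. The morphism $\fL_U\to\calE_v$ factors through the subbundle $\calE'=\calE^0_{v_1}\boxplus\calE_{v_2}$ of $\calE_v|_{\fT'}$.

By (F1), the base change of $\fT_{v'}\times\fT_{v''}\to\fT_v$ to $\fT'$ is a disjoint union. Its terms are indexed by the decompositions $v_k=v_k'+v_k''$, $k=1,2$, with $v_1'+v_2'=v'$. On each term, the base change of $\rho$ to $\calE'$ is the product $\rho_1\times\rho_2$ of the direct sum maps for the two factors. The excess bundle is $\calE^{\off}/(\calE')^{\off}$. The excess intersection formula \cite[Proposition 6.6]{F} gives
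\[
\rho^!=e\big(\calE^{\off}/(\calE')^{\off}\big)\,(\rho_1\times\rho_2)^! .
\]
Using (F3), we find that on the corresponding part of $\fF_U$,
\begin{equation}\label{eq:gen}
\Delta_{v',v''}(\xi)=[U]\times\Delta_{v_1',v_1''}(a)\times\Delta_{v_2',v_2''}(m).
\end{equation}

Each coefficient of \eqref{eq:gen} is a finite sum of classes $[U]\times a'\times a''\times m'\times m''$. Let $\xi'$ and $\xi''$ be extensions defining $a'\cdot m'$ and $a''\cdot m''$. Pull $\xi'\times\xi''$ back along the diagonal of $S$, and push the result forward to $\fF_S$. This extends the given class, and its fiber at $0$ is $(a'\cdot m')\otimes(a''\cdot m'')$. Lemma \ref{lem:sp}, applied to $\fF_S$, completes the proof.
\end{proof}

\subsection{The structure of $\calA$ and $\calB$}
\begin{theorem}\label{thm:free}
The ring $\calA$ is a polynomial ring over $\bbZ$ on bihomogeneous generators $y_\alpha$. The $\calA$-module $\calB$ is free on bihomogeneous generators $m_\beta$.
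\end{theorem}
\begin{proof}
We first work modulo a prime $p$, without changing the notation. Let $\calA_+$ be the part of $\calA$ with $v\ne0$. Lift bihomogeneous bases of $\calA_+/\calA_+^2$ and $\calB/\calA_+\calB$ to elements $y_\alpha$ and $m_\beta$, with dimension vectors $v_\alpha$ and $v_\beta$. They generate $\calA$ and $\calB$, by induction on $|v|=\sum_iv^i$.

{\bf Step 1.} Let $\eta_\alpha:\calA\to\bbF_p$ be the functional dual to $y_\alpha$ which kills $1$ and $\calA_+^2$. Let $\partial_\alpha$ be the coefficient of $z^0$ in $(\id\otimes\eta_\alpha)\Delta$. By Lemma \ref{lem:cop} for $Q^0$, it is a derivation of $\calA$. It satisfies $\partial_\alpha y_{\alpha'}=\delta_{\alpha\alpha'}$ whenever $|v_{\alpha'}|\le|v_\alpha|$.

Suppose $f(y)=0$, where $f$ is a nonzero polynomial, homogeneous of degree $v$, with $|v|$ minimal. Suppose that some partial derivative $f_\alpha$ is nonzero, and choose such an $\alpha$ with $|v_\alpha|$ maximal. Applying $\partial_\alpha$ gives $f_\alpha(y)=0$, which contradicts minimality. So all partial derivatives vanish, and $f=g^p$. By Lemma \ref{lem:lead}(i), there are no nonzero homogeneous nilpotents. Hence $g(y)=0$, again contradicting minimality. Thus the $y_\alpha$ are algebraically independent.

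{\bf Step 2.} Suppose $\sum_\beta a_\beta\cdot m_\beta=0$ is a nontrivial homogeneous relation. Choose $\beta$ with $a_\beta\ne0$ and $|v_\beta|$ maximal. Let $\eta:\calB\to\bbF_p$ be the functional dual to $m_\beta$ which kills $\calA_+\calB$. By Lemma \ref{lem:cop}, the coefficient of $z^0$ in $(\id\otimes\eta)\Delta$ is an $\calA$-linear endomorphism of $\calB$. It sends $m_\beta$ to $1$, and kills the other generators in the relation. So $a_\beta\cdot1=0$, which contradicts Lemma \ref{lem:lead}(ii).

{\bf Step 3.} We return to integer coefficients. By Steps 1 and 2, and induction on $|v|$, the number of generators modulo $p$ in each bidegree is determined by the ranks of $\calA$ and $\calB$. It is thus independent of $p$. So the bigraded pieces of $\calA_+/\calA_+^2$ and $\calB/\calA_+\calB$, which are finitely generated groups, are free. Lift bases of them. The resulting surjections $\bbZ[y_\alpha]\to\calA$ and $\bigoplus_\beta\calA\,m_\beta\to\calB$ are, in each bidegree, maps between free groups of the same finite rank. Hence they are bijective.
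\end{proof}

\section{Proof of Theorem \ref{thmB}}

\subsection{Divided monomials}
Fix $v$. Let $\kappa$ run over the monomials $\prod_\alpha y_\alpha^{k_\alpha}\cdot m_\beta$ of dimension vector $v$, and let $d_\kappa$ be the dimension of $\kappa$. Let $S_\kappa$ be the affine space of tuples $(f_\alpha)$ of monic polynomials of degrees $k_\alpha$. We have a finite map
\[
\pi_\kappa:S_\kappa\to B_v,\qquad(f_\alpha)\mapsto u^{v_\beta}\prod_\alpha f_\alpha^{v_\alpha}.
\]
The space $S_\kappa$ is the quotient of $\bbA^{\sum k_\alpha}$ by the group $\prod_\alpha\fS_{k_\alpha}$. This group acts freely on the set $U$ of distinct nonzero coordinates.

Represent each $y_\alpha$ and $m_\beta$ by a cycle on a finite-dimensional approximation of its stack. The cycle $[U]\times\prod_\alpha y_\alpha^{\times k_\alpha}\times m_\beta$ is invariant, so it descends to the free quotient. Let $\xi_\kappa\in\CH(\fL_{S_\kappa})$ be any extension of its class. Let $\bar\xi_\kappa\in\CH(\fL_v)$ be the pushforward.

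\begin{lemma}\label{lem:stalk}
Let $b$ be a point of $B_v$ over an algebraically closed field. The classes $(\xi_\kappa)_s$, for all $\kappa$ and all $s\in\pi_\kappa^{-1}(b)$, form a basis of $\CH(\fL_b)$.
\end{lemma}
\begin{proof}
We may compute $(\xi_\kappa)_s$ after flat pullback to $\bbA^{\sum k_\alpha}$. If $s=(f_\alpha)$, then Lemma \ref{lem:fusion} gives
\[
(\xi_\kappa)_s=\mathop{\times}_{c\ne0}\Big(\prod_\alpha y_\alpha^{\operatorname{ord}_cf_\alpha}\Big)\times\Big(\prod_\alpha y_\alpha^{\operatorname{ord}_0f_\alpha}\cdot m_\beta\Big).
\]
As $(\kappa,s)$ varies, every tuple of monomials with the dimension vectors in \eqref{eq:fiber} occurs exactly once. Now apply Theorem \ref{thm:free} and Lemma \ref{lem:cell}.
\end{proof}

\begin{lemma}\label{lem:galois}
For any field $K\supset\bbC$ and $b\in B_v(K)$, the map $\CH(\fL_b)\to\CH(\fL_{b,\bar K})$ is injective.
\end{lemma}
\begin{proof}
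Filter $\fL_b$ by the dimension of the orbit of $l$. Over $\bar K$, the localization sequences are short exact by \eqref{eq:fiber} and Lemma \ref{lem:cell}. A diagram chase reduces us to a single Galois orbit of cells. We view this as one geometric cell, defined over a finite extension $K'$ of $K$. The kernel of the base change map is torsion, so it suffices to show that the Chow group of this stack is torsion-free.

By the rational canonical form, the class of $l$ contains a $K'$-point. So the stack is a vector bundle over the classifying stack of the automorphism group of this point. Modulo its unipotent radical, this group is a product of Weil restrictions of general linear groups. The classifying stack of such a product is approximated by products of Weil restrictions of Grassmannians. These are smooth projective varieties with a $\Gm$-action whose fixed scheme is finite. By the Bia\l ynicki-Birula decomposition over an arbitrary field \cite{Br}, their Chow groups are sums of Chow groups of the fixed points. Hence they are free.
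\end{proof}

\subsection{Property (S)}
\begin{theorem}\label{thm:S}
The stacks $\fL_v$ and $[\Lambda_v/G_v]$ have property (S). The classes $\bar\xi_\kappa$ form a basis of $\CH(\fL_v)$.
\end{theorem}
\begin{proof}
{\bf Step 1: homology of $\fL_v$.} Fix a large integer $M$. Replace $\fL_v$ by a finite-dimensional approximation which computes the homology of $\fL_v$, and of all the fibers of $\chi$, in degrees $\ge-2M-2$. We shift degrees so that they agree with those of the stack.

The space $S_\kappa$ is smooth, and $\xi_\kappa$ has dimension $d_\kappa+\dim S_\kappa$. By Verdier duality and base change, the homology class of $\xi_\kappa$ is a morphism $\pi_\kappa^*R\chi_!\bbZ\to\bbZ_{S_\kappa}[-2d_\kappa]$. By adjunction we obtain
\[
R\chi_!\bbZ\longrightarrow\bigoplus_{d_\kappa\ge-M}\pi_{\kappa*}\bbZ_{S_\kappa}[-2d_\kappa].
\]
On the stalk at $b$, this is the pairing of $H_c^*(\fL_b)$ with the classes $(\xi_\kappa)_s$. The fiber $\fL_b$ has property (S). So by Lemma \ref{lem:stalk}, the morphism is an isomorphism on cohomology sheaves in degrees $\ge-2M$.

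It therefore induces an isomorphism on $H^j_c(B_v,-)$ for $j>2\dim B_v-2M$. The group $H_c^*(S_\kappa)$ is $\bbZ$, concentrated in the top degree. The corresponding component of the induced map is the pairing with $\bar\xi_\kappa$. Let $M$ grow, and apply the universal coefficient theorem. We find that the classes $\cl(\bar\xi_\kappa)$ form a basis of $H^{\BM}_*(\fL_v,\bbZ)$.

{\bf Step 2: Chow groups of $\fL_v$.} We show that the $\bar\xi_\kappa$ span $\CH(\fL_v)$. For a locally closed subset $Y\subset B_v$, define
\[
\Phi_Y:\bigoplus_\kappa\CH(\pi_\kappa^{-1}Y)\to\CH(\fL_Y)
\]
as follows. A class $\gamma$ is sent to the pushforward of $\delta^!(\gamma\times\xi_\kappa)$, where $\delta$ is the diagonal of $S_\kappa$. These maps commute with open restriction and with pushforward from closed subsets.

Let $b$ be a generic point of $Y$, with residue field $K$. Over $\bar K$, a class in $\CH(\fL_b)$ is Galois invariant. It is thus a combination of orbit sums of the basis in Lemma \ref{lem:stalk}. These orbit sums are the images of the points of $\pi_\kappa^{-1}(b)$. By Lemma \ref{lem:galois}, the map $\Phi_Y$ is surjective in the limit over the neighborhoods of $b$.

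So for $Y$ closed, any class in $\CH(\fL_Y)$ is, modulo the image of $\Phi_Y$, supported over a smaller closed subset. By Noetherian induction, $\Phi_Y$ is surjective. Take $Y=B_v$, and use $\CH(S_\kappa)=\bbZ[S_\kappa]$. Together with Step 1, this proves the assertions about $\fL_v$.

{\bf Step 3: passage to $\Lambda_v$.} Let $F=(\tr W)^{-1}(1)\subset\bM_v$. Consider the maps of pairs of smooth varieties
\begin{equation}\label{eq:pairs}
(\bX_v,\bX_v\setminus\Lambda_v)\longleftarrow(\bM_v,F)\longrightarrow(\bY_v,\bY_v\setminus\bL_v).
\end{equation}
On each member of the pairs, these maps are torsors under equivariant vector bundles. On approximations to the Borel construction, they therefore induce isomorphisms in relative motivic cohomology and in relative singular cohomology. These isomorphisms are compatible with the natural map between the two theories. For $Z$ closed in a smooth variety $X$, we have $H^{2c}(X,X\setminus Z;\bbZ(c))=\CH_{\dim X-c}(Z)$ by \cite[Lecture 19]{MVW}. So property (S) passes from $\fL_v$ to $[\Lambda_v/G_v]$.
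\end{proof}

\section{Algebraic $K$-theory vs topological $K$-theory}

In case (a), the bijectivity of $\cl$ follows from Theorem \ref{thm:S} by a general argument, which is given in Lemma \ref{lem:borel}. In this section we treat case (b). We write $G_0$ for the Grothendieck group of coherent sheaves.

\begin{lemma}\label{lem:fg}
The $R(\bG_v)$-module $G_0^{\bG_v}(\Lambda_v)$ is finitely generated.
\end{lemma}
\begin{proof}
Apply localization and homotopy invariance in equivariant algebraic $K$-theory \cite{Th} to \eqref{eq:pairs}. This gives $G_0^{\bG_v}(\Lambda_v)\cong G_0^{\bG_v}(\bL_v)$.

Stratify $B_v$ by the multiplicity $v_0$ of the root $0$ and the multiplicities $v_1,\dots,v_k$ of the other roots. Let $\fS\subset\fS_k$ be the group permuting equal multiplicities. By (F1)--(F3), the part of $[\bL_v/\bG_v]$ over a stratum is
\[
\Big[\Big(U\times\prod_{r=1}^k\bN^0_{v_r}\times\bN_{v_0}\Big)\Big/\mathbf H\Big],\qquad
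\mathbf H=\Big(\prod_{r=1}^kG^0_{v_r}\rtimes\fS\Big)\times G_{v_0}\times D .
\]
Here $U\subset\bbA^k$ is open in a representation of $\mathbf H$. The map to $B\bG_v$ comes from an embedding $\mathbf H\subset\bG_v$. Indeed, $l^j$ identifies the invertible part of $V^{\tau^ji}$ with that of $V^i$, up to a character of $D$.

The group $\mathbf H$ has finitely many orbits on the tuples of nilpotent operators. So $[\bL_v/\bG_v]$ has a finite stratification by stacks $[U'/H']$, where $H'\subset\bG_v$ is a closed subgroup and $U'$ is open in a representation of $H'$. The group $G_0^{H'}(U')$ is a quotient of $R(H')$. This is the representation ring of a maximal compact subgroup of $H'$, and it is finite over $R(\bG_v)$ by \cite[Proposition 3.2]{Se}. The localization sequence gives the lemma.
\end{proof}

\begin{prop}\label{prop:K}
The map $\cl:G_0^{\bG_v}(\Lambda_v)\to K^*_{\bG_v,\Lambda_v}(\bX_v)$ is an isomorphism of free $R(D)$-modules. In particular, the odd part of the target vanishes.
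\end{prop}
\begin{proof}
Put $\bT=T_v\times D$ and $R=R(\bT)$. By the projective bundle formula, replacing $\bG_v$ by $\bT$ tensors both sides with $R$, which is free of finite rank over $R(\bG_v)$. So we consider
\[
\cl:M'=G_0^{\bT}(\Lambda_v)\longrightarrow M=K^*_{\bT,\Lambda_v}(\bX_v).
\]
The $R$-module $M'$ is finitely generated by Lemma \ref{lem:fg}. So is $M$, because a semialgebraic pair has finite equivariant homotopy type. We show that $\cl$ is bijective and that $M$ is flat over $R(D)$. Both claims can be checked at each maximal ideal $\fm\subset R$.

{\bf Step 1.} Suppose $\fm$ contains the augmentation ideal $J$. Choose a basis $\omega_1,\dots,\omega_r$ of the characters of $\bT$. The localization sequence gives
\[
G_0\big(\Lambda_v\times^{\bT}(\bbC^k\setminus0)^r\big)=M'\big/\big((1-\omega_1)^k,\dots,(1-\omega_r)^k\big)M'.
\]
Also $G_0[\beta^{\pm1}]=\Omega\otimes_{\bbL}\bbZ[\beta^{\pm1}]$ on singular varieties, by \cite{Dai}. So the $J$-adic completion of $M'$ is the degree zero part of the algebraic theory in case (a), for $E=KU$. By the completion theorem \cite{AS}, the completion of $M$ is the corresponding topological group.

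The stack $[\Lambda_v/T_v]$ has property (S), by Theorem \ref{thm:S} and the projective bundle formula. By Lemma \ref{lem:borel}, the completion of $\cl$ is bijective. Moreover, the completion of $M$ is a product of copies of the completion of $R(D)$, so it is flat over $R(D)$. Since $J$-adic completion is faithfully flat at $\fm$, both claims hold at $\fm$.

{\bf Step 2.} Let $\fm$ be arbitrary. Its residue field is finite, say with $q+1$ elements. Extend scalars from $\bbZ$ to $\calO=\bbZ[e^{2\pi i/q}]$, and choose a maximal ideal $\fm'$ over $\fm$. It suffices to prove the claims at $\fm'$.

Reduction modulo $\fm'$ is bijective on $q$-th roots of unity. So there is an element $g\in\bT$ with $g^q=1$, such that $\omega-\omega(g)\in\fm'$ for every character $\omega$. In particular, $1-\omega$ is a unit at $\fm'$ whenever $\omega(g)\ne1$.

Consider pushforward and refined pullback along $\bX_v^g\subset\bX_v$. In either theory, both of their composites are multiplication by the Euler class of $\bX_v/\bX_v^g$. This class is a unit at $\fm'$. So we may replace $\Lambda_v\subset\bX_v$ by $\Lambda^g_v\subset\bX_v^g$.

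Now $g$ acts trivially on the spaces, so both modules are graded by the eigenvalues of $g$. Multiplication by the eigenvalue is an automorphism of each module, and it commutes with $\cl$. It is semilinear for the automorphism $\omega\mapsto\omega(g)\omega$ of $R\otimes\calO$. The latter preserves $R(D)\otimes\calO$, and carries $\fm'$ to a maximal ideal containing $J$. By Lemma \ref{lem:fixed}, Step 1 applies to $\Lambda_v^g\subset\bX_v^g$. This proves both claims.

{\bf Step 3.} By \eqref{eq:dr} for the group $\bT$, and by Lemma \ref{lem:split}, the module $M$ is a direct sum of finitely generated $R(D)$-modules. These are flat, hence projective. So the direct summand $K^*_{\bG_v,\Lambda_v}(\bX_v)$ of $M$ is projective. Every projective module over a Laurent polynomial ring over $\bbZ$ is free: see \cite{Sw} in the finitely generated case, and \cite{Ba} otherwise.
\end{proof}

\section{Conclusions}

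\subsection{The main theorem}
Pushforward along $\iota:\Lambda_v\hookrightarrow\bX_v$ gives the map $\iota_*:\calP(A)\to\bigoplus_vA_{\bG_v}(\mathrm{pt})$ to the shuffle algebra \cite{YZ1}. For its injectivity we need a condition on the torus.

\begin{assumption}\label{ass}
We have $\hbar\ne0$, and $t_h\notin\bbZ\hbar$ for every $h\in H$ whose two ends lie in the same $\tau$-orbit.
\end{assumption}

For $\tau=1$, this is the geometric assumption of \cite{JN}. It always holds for the two-dimensional torus scaling $x$ and $x^*$. If $\tau=1$ and $Q$ has no edge loops, it only requires $\hbar\ne0$.

\begin{theorem}\label{thm:main}
Let $(A,E)$ be as in (a) or (b).
\begin{enumerate}
\item The map $\Xi=\pi^*\circ\cl:\calP(A)\to\calH^\epsilon(E)$ is an isomorphism of $\bbN^I$-graded algebras.
\item Each $\calP(A)_v$ is free over $R(D)$ in case (b), and topologically free over $E_D(\mathrm{pt})$ in case (a).
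\item For $a\in\calP(A)$ and $m\in A_{G_w\times D}(\fM(v,w))$, we have $\cl(m\cdot a)=\cl(m)\cdot\Xi(a)$.
\item Let Assumption \ref{ass} hold, and in case (a) let $E^*$ be torsion-free. Then $\iota_*$ is injective. Every nonzero element of $\calP(A)$ acts nontrivially on the class $1$ of some $\fM(0,w)$, in both theories.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $\cl:\calP(A)\to\calP(E)$ is bijective, and (2) holds. This follows from Theorem \ref{thm:S} and Lemma \ref{lem:borel} in case (a), and from Proposition \ref{prop:K} in case (b). Proposition \ref{prop:mult} then gives (1) and (3).

For (4), we follow the localization argument of \cite{D2,SV2}, which (2) makes available over the integers. Under \eqref{eq:dr}, the map $\iota_*$ becomes the map $E_{\bG_v,\bL_v}(\bY_v)\to E_{\bG_v}(\bY_v)$ which forgets supports.

First let $E$ be $H\bbZ$, or equivariant $K$-theory. The variety $\bN_v\subset\bL_v$ is the zero locus of $\chi$. The $D$-weights of $B_v$ are nonzero multiples of $\hbar$. So the Euler class of $B_v$ is a nonzero element of $E_D(\mathrm{pt})$, and multiplication by it factors through $E_{\bG_v,\bN_v}(\bY_v)$. By (2), this multiplication is injective. It therefore suffices to show that $E_{\bG_v,\bN_v}(\bY_v)\to E_{\bG_v}(\bY_v)$ is injective.

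A nonzero class in the source comes from a closed union of cells, with nonzero restriction to a cell $Y$ which is open in that union. The restriction of its image to $Y$ is this nonzero class, times the Euler class of the normal bundle of $Y$ in $\bY_v$. The ring $E_{\bG_v}(Y)$ embeds in the domain $E_{T'\times D}(\mathrm{pt})$. Here $T'$ scales the Jordan blocks of $l$, and $D$ acts on a Jordan basis with weights in $\bbZ\hbar$. It remains to see that all normal weights are nonzero.

A weight involving two different blocks is nonzero on $T'$. Within one block, the directions normal to the orbit of $l$ have weights $-k\hbar$ with $k\ge1$. The entries of $x_h$ within one block have weights in $t_h+\bbZ\hbar$, and such entries occur only if the ends of $h$ lie in one $\tau$-orbit. These weights are nonzero by Assumption \ref{ass}.

For general $E$ in case (a), write a nonzero class as $\sum_jr_je_j$, in the notation of the proof of Lemma \ref{lem:borel}. Let $c$ be the least codimension $c_j$ with $r_j\ne0$. In the skeletal filtration, the image of the class has leading term
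\[
\sum_{c_j=c}\iota_*(e_j)\otimes r_j\in H^{2c}(B\bG_v,\bbZ)\otimes E^* .
\]
This is nonzero by the case $E=H\bbZ$, since $E^*$ is flat over $\bbZ$. So $\iota_*$ is injective.

Finally, let $0\ne a\in\calP(A)_v$, and take $w^k=v^{\tau k}$. On the open subset of $\fM(v,w)$ where $\mathbf j$ is invertible, the equation reads $\mathbf i=-\mu\,\mathbf j^{-1}$. So the quotient of this subset by $G_w\times D$ is $[\bX_v/\bG_v]$, and the locus $\mathbf i=0$ in it is $[\Lambda_v/\bG_v]$. By the definition of the action, the restriction of $1\cdot a$ to this subset is $\iota_*(a)\ne0$. The same holds in the theory $E$.
\end{proof}

\begin{remark}
Let $\tau=1$, and let $E$ be ordinary cohomology with coefficients in any commutative ring. Then $\epsilon(N)=\prod_i(-1)^{v_1^iv_2^i}$. Rescaling $\Xi$ by $\prod_i(-1)^{\binom{v^i}2}$ in degree $v$ gives an isomorphism onto the untwisted critical CoHA. The same rescaling of the modules matches the actions. These are the signs of \cite{YZ2}.
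\end{remark}

\subsection{The hypotheses}\label{sec:sharp}

\begin{example}
The twist is needed. Let $Q$ have one vertex and no arrows, let $D$ be trivial, and use $K$-theory. Then $N$ is the tangent representation of $G_v/P$. So the untwisted critical product is plain symmetrization, and it is commutative. In $\calP(A)$, the product of $f,g\in\bbZ[z^{\pm1}]$ is the symmetrization of $-f(z_1)g(z_2)z_2/z_1$. Hence $1$ and $z$ do not commute.
\end{example}

\begin{example}
The action of $\tau$ must be assumed free. Let $Q$ have one vertex and two loops, exchanged by $\tau$. For $v=1$ we have $\tr W=l(x_1-x_2)(x_1^*-x_2^*)$. So $\Lambda_1$ is the product of $\bbA^2$ with two crossing lines, and it has odd Borel--Moore homology. For trivial $D$ and $E=H\bbQ$, the map $\Xi$ is not surjective.
\end{example}

\begin{example}
The shuffle embedding fails for $E=H\bbF_2$. Take the Jordan quiver, with $v=3$, and let $D=\Gm^2$ scale $x,x^*$ with weights $t_1,t_2$. By the projective bundle formula, we may work with $\bT=T_v\times D$.

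Embed $\Gamma=\{\pm1\}^2\subset D$ in $\bT$ so that a basis $e_0,e_1,e_2$ of $V$ has characters $0,t_1,t_2$. A point of $\bX_v^\Gamma$ has the form
\[
xe_0=ae_1,\quad xe_1=a'e_0,\quad x^*e_2=be_0,\quad x^*e_0=b'e_2,\quad xe_2=x^*e_1=0 .
\]
Thus $\Lambda_v^\Gamma=\{ab=a'b'=0\}$. Let $\gamma$ be the sum of the classes of the planes $\{a=b'=0\}$ and $\{a'=b=0\}$. The weights of $a,a'$ agree modulo $2$, and so do those of $b,b'$. So $\gamma$ maps to zero in the homology of $\bX_v^\Gamma$, and hence of $\bX_v$.

However, the pushforward of $\gamma$ to $\Lambda_v$ is nonzero. Indeed, its refined pullback to $\Lambda_v^\Gamma$ is $e(\bX_v/\bX_v^\Gamma)\gamma$. Restrict this class to the group $\Gamma$ and to a general point of the first plane. The result is a product of nonzero elements of the domain $H^*(B\Gamma,\bbF_2)$.
\end{example}

The last example concerns $\iota_*$ only. We do not know whether the action on quiver varieties remains faithful without the hypotheses of Theorem \ref{thm:main}(4).

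\appendix
\section{Two facts on equivariant cohomology theories}

\subsection{From Chow groups to cobordism}
We call a graded module \emph{topologically free} if it is a degreewise product of shifted copies of the base ring.

\begin{lemma}\label{lem:borel}
Let $G$ be a product of general linear groups, and put $\bG=G\times D$. Let $Z$ be a closed invariant subvariety of a representation $X$ of $\bG$. Suppose that $[Z/G]$ has property (S). Then in case (a), the map $\cl:A_{\bG}(Z)\to E_{\bG,Z}(X)$ is an isomorphism of topologically free $E_D(\mathrm{pt})$-modules.
\end{lemma}
\begin{proof}
Approximate $BD$ by products of projective spaces. Over their affine cells, the fibration $[Z/\bG]\to BD$ is trivial, with fiber $[Z/G]$. By Lemma \ref{lem:cell}(1), the stack $[Z/\bG]$ has property (S). Its Chow group has a basis consisting of the products of the monomials in $\CH^*(BD)$ with lifts of a basis of $\CH([Z/G])$.

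Let $Z_k\subset X_k$ be the approximations to the Borel construction for $\bG$. The transition maps $\Omega(Z_{k+1})\to\Omega(Z_k)$ are surjective, by homotopy invariance and localization. So we can lift the above basis, keeping its product form, to classes $e_j\in\Omega_{\bG}(Z)$. Let $c_j$ be the codimension of $e_j$ in $X$. There are finitely many $e_j$ in each codimension, and $e_j$ vanishes on $Z_k$ if $c_j>\dim X_k$. We obtain maps of inverse systems
\begin{equation}\label{eq:tower}
\bigoplus_{c_j\le\dim X_k}E^*e_j\longrightarrow A(Z_k)\longrightarrow E_{Z_k}(X_k).
\end{equation}

The first map is surjective. To see this, choose $k'\ge k$ so that $Z_{k'}$ computes the equivariant Chow groups in codimension $\le\dim X_k$. We have $\Omega\otimes_{\bbL}\bbZ=\CH$. By the graded Nakayama lemma, $\Omega(Z_{k'})$ is generated over $\bbL$ by the $e_j$ and by classes of codimension $>\dim X_k$. The latter vanish on $Z_k$.

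The composite in \eqref{eq:tower} is a pro-isomorphism. Indeed, the pairs $(X_k,X_k\setminus Z_k)$ define finite spectra. The integral cohomology of their colimit is even, free and of finite type. So the colimit has a cell structure with one cell of dimension $2c_j$ for each $j$. Its skeleta form another sequence of finite spectra with the same colimit, and so they give an isomorphic pro-system in $E$-cohomology. By the Atiyah--Hirzebruch spectral sequence, the $E$-cohomology of the $2c$-skeleton is free on the $e_j$ with $c_j\le c$.

Hence both maps in \eqref{eq:tower} are pro-isomorphisms. Passing to the limit proves the lemma.
\end{proof}

\subsection{A splitting of critical $K$-theory}
The following is a version of the argument of Atiyah--Bott and Kirwan \cite{Kir}.

\begin{lemma}\label{lem:split}
Let $T$ and $D$ be tori, let $\bM$ be a representation of $T\times D$, and let $f$ be an invariant polynomial on $\bM$. Then $K^*_{T\times D}(\bM,\{\re f>0\})$ is a direct sum of finitely generated $R(D)$-modules.
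\end{lemma}
\begin{proof}
For an invariant subset $Y\subset\bM$, put $K_f(Y)=K^*_{T\times D}(Y,Y\cap\{\re f>0\})$. Fix a rational inner product on the characters of $T$. Choose a rational character $\theta$ whose orthogonal projections to the various subspaces spanned by weights of $\bM$ are pairwise distinct.

For $y\in\bM$, let $C_y$ be the cone spanned by the $T$-weights occurring in $y$. Let $\nu(y)$ be the shortest vector in $C_y-\theta$. The level sets $Y_\nu$ of this function form a finite stratification, ordered by $|\nu|$. Decompose $\bM=\bM_-\oplus\bM_0\oplus\bM_+$ by the sign of the inner product with $\nu$. Then
\[
Y_\nu=Z_\nu\times\bM_+,\qquad Z_\nu=\{y\in\bM_0\mid\theta+\nu\in C_y\},
\]
and $Z_\nu$ is open in $\bM_0$. By invariance, $f|_{Y_\nu}$ is pulled back from $Z_\nu$. Thus $K_f(Y_\nu)=K_f(Z_\nu)$.

For $y\in Z_\nu$, the vector $\theta+\nu$ is the projection of $\theta$ to the span of $C_y$. It is also the projection to the span of all the weights of $\bM_0$. By the choice of $\theta$, these two spans coincide. So a subtorus $T_\nu$ acts trivially on $Z_\nu$, and $T/T_\nu$ acts with finite stabilizers. Hence $K_f(Z_\nu)$ is a direct sum, over the characters of $T_\nu$, of finitely generated $R(D)$-modules.

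Let $U$ be an open union of strata in which $Y_\nu$ is closed. The pushforward $K_f(Y_\nu)\to K_f(U)$, followed by restriction to $Y_\nu$, is multiplication by $\prod(1-\omega^{-1})$. Here $\omega$ runs over the weights of $\bM_-$, each of which is nontrivial on $T_\nu$. So for each $\omega$, the module $K_f(Y_\nu)$ has the form $M[\omega^{\pm1}]$ for an $R(D)$-module $M$, and $1-\omega^{-1}$ has an $R(D)$-linear left inverse. The Gysin sequences therefore split, and $K_f(\bM)\cong\bigoplus_\nu K_f(Z_\nu)$.
\end{proof}

\end{document}
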